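\documentclass[11pt]{amsart}
\usepackage{palatino}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\PP{\mathbf{P}}
\def\OO{\mathcal{O}}
\def\cH{\mathcal{H}}
\def\cM{\mathcal{M}}
\def\cP{\mathcal{P}}
\def\cY{\mathcal{Y}}
\def\cC{\mathcal{C}}
\def\cR{\mathcal{R}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\mm{\overline{\mathcal{M}}}
\def\hh{\overline{\mathcal{H}}}
\def\kk{\mathfrak{K}}
\def\EE{\mathbb{E}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{The Kodaira dimension of Hurwitz spaces of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
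\maketitle

In this paper we determine the Kodaira dimension of the Hurwitz spaces of all sufficiently large degrees, in every genus. The Hurwitz space $\cH_{g,k}$ is the irreducible complex variety of dimension $2g+2k-5$ parametrizing simply branched covers $C\to\PP^1$ of genus $g$ and degree $k$, up to isomorphisms of source and target. The branch points are not ordered. It is classical that $\cH_{g,k}$ is unirational for $k\leq 5$, see \cite{AC}, and further unirational cases have been found in \cite{G} and \cite{ST}, among other places. Schreyer and Tanturri \cite[Question 1]{ST} ask whether only finitely many of the spaces with $g\geq 10$ and $k\geq 6$ are unirational.

When $g\leq 2k-2$, the space $\cH_{g,k}$ dominates $\cM_g$, and in large genus its Kodaira dimension can be deduced from \cite{HM} and \cite{EH2}. The difficult range is $g\geq 2k-1$. There $\cH_{g,k}$ is birational to the \emph{gonality stratum} $\cM^1_{g,k}\subset \cM_g$ of curves with a $\mathfrak g^1_k$, which is irreducible of codimension $g+2-2k$, see \cite{AC}. A recent theorem of Farkas \cite[Corollary 1.4]{F} shows that this stratum is not uniruled if its codimension is at most $(g-1)/1250$. Farkas and Mullane \cite{FM} obtained bigness results for the canonical class when the branch points are ordered, but these do not descend to $\cH_{g,k}$. We prove the following:

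\begin{theorem}\label{main}
There is an absolute constant $k_0$ such that for all $k\geq k_0$, the Hurwitz space $\cH_{g,k}$ is of general type if and only if $g\geq k$. In particular, in every genus, all gonality strata $\cM^1_{g,k}$ with $k_0\leq k\leq (g+1)/2$ are of general type.
\end{theorem}

The necessity of the condition $g\geq k$ is known. For large $k$, the space $\cH_{g,k}$ has Kodaira dimension $3g-3$ if $g=k-1$, and it is uniruled if $g\leq k-2$, see \cite{Mu}. For $g<k$ it is moreover unirational when $g\leq 9$, see \cite{ST}. When $10\leq g<k$, it dominates the universal Picard variety, which has non-negative Kodaira dimension \cite{CKV}. Thus the question of Schreyer and Tanturri is reduced to finitely many degrees:

\begin{corollary}
For $k\geq k_0$, the space $\cH_{g,k}$ is unirational if and only if $g\leq 9$.
\end{corollary}

The constant $k_0$ is effective, but we have not computed it, and we make no claim about smaller degrees. Theorem \ref{main} rests on the following statement, in which $\lambda$ denotes the Hodge class:

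\begin{theorem}\label{psef}
Let $k\geq k_0$ and $g\geq 2k-2$. If $X$ is a resolution of the admissible covers compactification of $\cH_{g,k}$, then $K_X-\frac1k\lambda$ is pseudo-effective.
\end{theorem}

We test this class on curves through a general point of $X$, and work with the Galois closure of the resulting family of covers. Section 2 bounds $K_X$ from below, taking the singularities into account. Sections 3 and 4 show that a curve violating Theorem \ref{psef} would essentially meet only two kinds of degenerations, those in which the cover acquires a node or a triple ramification point. The tools are the Hodge index theorem and the Brill-Noether divisor on $\mm_g$. That divisor may well contain $\cM^1_{g,k}$, but for $k\geq\sqrt g$ it does so with negligible multiplicity. In Section 5 we compare the two remaining degenerations by applying Bogomolov's inequality to the bundles on $\PP^1$ attached to the irreducible representations of $\mathfrak S_k$. These bundles need not be balanced. The main point is that the resulting error admits a bound with a constant independent of $g$ and $k$.

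\section{Generalities about Hurwitz spaces}

We set $G:=\mathfrak S_k$ and $b:=2g+2k-2$. Until the proof of Theorem \ref{main}, we assume that $k$ is large and that $g\geq 2k-2$. The symbols $O(\cdot)$ and $o(1)$ refer to $k\to\infty$, and are uniform in $g$ and in all other data.

Passing to the Galois closure, we regard points of $\cH_{g,k}$ as $G$-covers. The smooth stack of twisted $G$-covers \cite{ACV} gives a compactification $\hh_{g,k}$, which is finite over $\mm_{0,b}/\mathfrak S_b$ and maps to $\mm_g$. We fix a projective resolution $X\to\hh_{g,k}$. Since $\cH_{g,k}\to\cM_g$ is generically finite onto its image, $\lambda$ is big and nef on $X$. We also fix a dense open set $X^0\subset X$ lying over $\cH_{g,k}$, which will be shrunk finitely many times.

\begin{definition}
A \emph{test family} is a non-constant map $B\to X$ from a smooth projective curve, with image meeting $X^0$, which is induced by a family of admissible $G$-covers
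$$f:\cY\longrightarrow\cP,\qquad \cP\longrightarrow B.$$
Here $(\cP,\sigma_1,\ldots,\sigma_b)$ is a family of stable pointed rational curves. We write $\cC:=\cY/\mathfrak S_{k-1}$ for the family of degree $k$ covers.
\end{definition}

Every curve meeting $X^0$ yields a test family after a finite base change. By \cite{BDPP}, a divisor class with non-negative degree on all curves meeting $X^0$ is pseudo-effective. We fix a test family, and denote the degrees of $\lambda$ and $\delta_i$ on it by the same symbols.

\subsection{The nodes of a test family}
Let $e$ be a node of a fibre of $\cP$, with local equation $xy=t^{\ell_e}$. Its vanishing cycle separates $j=j_e$ branch points, on the \emph{left}, from $b-j$ branch points, on the \emph{right}. Unless stated otherwise, $j\leq b/2$. A nearby smooth cover is described by transpositions $\tau_1,\ldots,\tau_b$ with product $1$, the first $j$ of which belong to the left. We set
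$$G':=\langle\tau_1,\ldots,\tau_j\rangle,\qquad G'':=\langle\tau_{j+1},\ldots,\tau_b\rangle,\qquad c:=\tau_1\cdots\tau_j\in G'\cap G''.$$

Let $\Gamma_e$ be the dual graph of the degree $k$ cover obtained by pinching only this vanishing cycle. It is connected and bipartite. Its left and right vertices are the orbits of $G'$ and of $G''$ on $\{1,\ldots,k\}$, and its edges are the cycles of $c$. An edge $i$ corresponding to a cycle of length $\mu_i$ gives a node of $\cC$ of thickness $\ell_e/\mu_i$. A vertex $v$ has a degree $k_v$, which is the size of the orbit, a genus $g_v$, and $j_v$ simple branch points. The Hurwitz formula reads
\begin{equation}\label{rh}
j_v=k_v+\mathrm{val}(v)+2g_v-2.
\end{equation}
A \emph{rational leaf} is a vertex of genus $0$ and valence $1$. An edge is \emph{inessential} if it is a bridge cutting off a part of arithmetic genus $0$, and \emph{essential} otherwise. We set $w_i:=0$ for inessential edges, $w_i:=3$ for essential bridges and $w_i:=1$ for the other edges. Let
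$$\psi_e:=\frac{j(b-j)}{b-1},\qquad \nu_e:=\sum_i\Bigl(\mu_i-\frac1{\mu_i}\Bigr),\qquad \epsilon_e:=\sum_i\frac{w_i}{\mu_i},$$
and $\psi:=-\sum\sigma_i^2$. Then
\begin{equation}\label{classes}
\psi=\sum_e\ell_e\psi_e,\qquad \lambda=\frac{\psi}8-\frac1{12}\sum_e\ell_e\nu_e,\qquad \delta_0+3\sum_{i\geq1}\delta_i=\sum_e\ell_e\epsilon_e.
\end{equation}
The first formula is the usual relation on $\mm_{0,b}$, and the third is a count of nodes. The second is the formula of \cite{KKZ}. It follows from Mumford's relation, since $\omega_{\cC/B}^2=\frac32\psi-k\sum\ell_e$.

A node with $j=2$ cuts off a component with two marked points, which we call a \emph{cherry}. It has \emph{type} $\Delta$, $T$ or $D$ according to whether $\tau_1$ and $\tau_2$ are equal, have exactly one letter in common, or are disjoint. We write $\ell_\Delta,\ell_T,\ell_D$ for the sums of the $\ell_e$ over the nodes of each type, and set
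$$\Psi:=\sum_{j_e\geq3}\ell_e\psi_e .$$
A node with $j=3$ is called \emph{special} in the following two cases:
\begin{enumerate}
\item[(s1)] $\tau_1=\tau_2=\tau_3$;
\item[(s2)] $G'$ is the symmetric group on three letters, and two of these letters form an orbit of $G''$. In this case $c$ is the transposition of these two letters.
\end{enumerate}

\section{The canonical class of a resolution}

We set $n_e:=2,\frac23,1$ for nodes of type $\Delta,T,D$ respectively, $n_e:=2$ for special nodes, and $n_e:=1$ for all other nodes. We define
$$\kk:=\sum_e\ell_e(\psi_e-1-n_e).$$
The next proof uses ages, as in \cite{HM}. The device of compensating for singularities by a boundary divisor appears in \cite{CCM}.

\begin{proposition}\label{can}
Every test family satisfies $K_X\cdot B\geq\kk$.
\end{proposition}

\begin{proof}
Let $\partial$ be the boundary of $\mm_{0,b}$. The class $K_{\mm_{0,b}}+\partial$ descends to $\mm_{0,b}/\mathfrak S_b$. It pulls back to a $\mathbb Q$-divisor $L$ on $X$ with $L\cdot B=\sum\ell_e(\psi_e-1)$. Comparing pluricanonical forms, we write $K_X=L+\sum_F(a(F)-1)F$, the sum being over the prime divisors of $X$. The number $\sum n_e\ell_e$ is the degree of a $\mathbb Q$-divisor pulled back from the boundary of the stack of twisted covers. It is therefore enough to prove that for every $F$,
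\begin{equation}\label{goal}
a(F)+\sum_e n_e\ell_e\geq1 .
\end{equation}
Here $e$ runs over the nodes of the stable pointed rational curve $P$ attached to a general point of $F$, and $\ell_e\in\mathbb Q_{>0}$ is the order along $F$ of the smoothing parameter of $e$.

Let $t$ be a local equation of $F$ at a general point. After extracting a root of $t$, the map to $\mm_{0,b}/\mathfrak S_b$ lifts to $\mm_{0,b}$, and the monodromy around $F$ gives an automorphism $\pi$ of $P$ permuting the marked points. Choose a local basis of $\Omega^1(\log\partial)$ consisting of eigenvectors of $\pi$, with eigenvalues of argument $2\pi\alpha_i$, where $0\leq\alpha_i<1$. The $i$-th form pulls back to $t^{\alpha_i}$ times a form with logarithmic poles along $F$. Hence $a(F)$ is at least the \emph{age} $\sum\alpha_i$. If $P$ is smooth and $\pi=1$, then $a(F)\geq1$, because regular forms pull back to regular forms. We exclude this case, and we may assume that the age is less than $1$.

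\smallskip
\noindent\emph{Step 1: the shape of $P$.}
As a representation of $\langle\pi\rangle$, the fibre of $\Omega^1(\log\partial)$ is the sum of the permutation representation on the nodes and of the cotangent spaces to the moduli of the components. An orbit of $m$ nodes contributes $(m-1)/2$ to the age. An orbit of $m$ components, each with $n$ special points, contributes at least $(n-3)(m-1)/2$. If $\pi$ exchanged the two sides of a node, the age would be at least $(b-4)/4$. It follows that $\pi$ preserves all components, except possibly for two cherries attached to the same component.

Suppose $\pi$ acts on a preserved component with order $m\geq2$, with $q$ free orbits of special points and $q_0\leq 2$ fixed special points. When $q_0=2$, the cotangent space has a basis
$$\frac{z^i}{\prod_{l=1}^q(z^m-c_l)}\Bigl(\frac{dz}z\Bigr)^2,\qquad 1\leq i\leq qm-1,$$
and each fixed point which is not special removes one of the two extreme values of $i$. The contribution is thus $q(m-1)/2$ if $q_0=2$, at least $q(m-1)/2-(m-1)/m$ if $q_0=1$, and $q(m-1)/2-1$ if $q_0=0$. The last case would force $b\leq8$. For a component which is not a cherry, the possibilities are therefore
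$$
\begin{array}{c|ccccc}
(m,q,q_0)&(2,1,2)&(2,2,1)&(2,1,1)&(4,1,1)&(3,1,1)\\ \hline
\text{contribution at least}&1/2&1/2&1/2&3/4&1/3
\end{array}
$$
In the third column, the contribution comes from two exchanged nodes. In the last column, the component is a tail with three marked points, which we call a \emph{triple}.

At most two components belong to this table. As $b$ is large, there is a component $P_0$, not a cherry, on which $\pi$ is the identity. Suppose $P_0$ meets at $e$ another component which is not a cherry, and on which $\pi$ has order $m\geq1$. Then $n_e\geq1$ and $\ell_e\in\frac1m\mathbb Z$. So (\ref{goal}) holds, unless that component is a triple and $\ell_e=\frac13$. A triple attached to $P_0$ contributes at least $\frac23$ to the left side of (\ref{goal}). A cherry attached to $P_0$ has $\ell_e\in\frac12\mathbb Z$, so it contributes at least $\frac13$. We are left with two cases: $P$ consists of $P_0$ and one or two cherries, or of $P_0$ and one triple with $\ell_e=\frac13$.

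\smallskip
\noindent\emph{Step 2: the monodromy of the cover.}
A loop around $F$ gives a braid which fixes the marked points of $P_0$, performs $2\ell_e$ half twists on each cherry, and rotates a triple by a third of a turn. This braid transforms $(\tau_1,\ldots,\tau_b)$ into its conjugate by some $\gamma\in G$. Let $M$ be the set of letters moved by $\gamma$. A transposition belonging to a marked point of $P_0$ commutes with $\gamma$, so it is either disjoint from $M$ or a cycle of $\gamma$. There are at most four other transpositions, and all of them together act transitively. As $k$ is large, $M\neq\{1,\ldots,k\}$.

Consider the first case. For a cherry of type $\Delta$, the element $\gamma$ commutes with its transposition. For a cherry of type $T$ or $D$, it commutes with $c$, and the support of each of the two transpositions lies in a cycle of $c$. Thus $M$ is $G$-invariant, and $\gamma=1$. The half twist acts on pairs of type $\Delta,T,D$ with orbits of length $1,3,2$ respectively. Hence $n_e\ell_e\geq1$ for each cherry.

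In the second case it suffices to show that $e$ is special, since then the left side of (\ref{goal}) is at least $\frac13+\frac23$. Replacing $\gamma$ by its inverse if necessary, we may assume that it conjugates $(\tau_1,\tau_2,\tau_3)$ into $(c\tau_3c^{-1},\tau_1,\tau_2)$. If (s1) fails, then $M\neq\emptyset$. The set $M$ is a union of $G''$-orbits of size at most $2$, so some $G'$-orbit $O$ meets both $M$ and its complement. Since $\gamma$ normalizes $G'$ and fixes a letter of $O$, it preserves $O$. Hence $\tau_1,\tau_2,\tau_3$ are all supported on $O$. As $c$ preserves $M$, it is not transitive on $O$, which excludes $|O|=4$. So $|O|=3$, and $\gamma$ exchanges the two letters $x,y$ of $O\cap M$. The odd element $c\in G'$ commutes with $\gamma$, so $c=(xy)$. Therefore $\{x,y\}$ is an orbit of $G''$, and (s2) holds.
\end{proof}

\section{The Hodge index theorem on the Galois closure}

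The Hodge index theorem has been applied to ramification curves before, for instance in Kulikov's work \cite{Ku} on Chisini's conjecture. We need an equivariant form which keeps track of the boundary.

For a transposition $\tau$, let $\cR_\tau\subset\cY$ be the union of the ramification curves over the $\sigma_i$ having stabilizer $\langle\tau\rangle$, and let $\cR:=\sum\cR_\tau$. \emph{All intersection numbers on $\cY$ are divided by $|G|$.} The $\cR_\tau$ are disjoint and $2\cR=f^*(\sum\sigma_i)$, so $\cR^2=-\psi/4$.

Let $U$ be a real orthogonal representation of $G$ with $U^G=0$, and let $u_\tau\in U$ be unit vectors such that $xu_\tau=u_{x\tau x^{-1}}$ for $x\in G$. For a node $e$, we set
$$S_e(U):=\max_{\phi'\in U^{G'},\ \phi''\in U^{G''}}\Bigl(2\sum_{i\leq j}\langle u_{\tau_i},\phi'\rangle+2\sum_{i>j}\langle u_{\tau_i},\phi''\rangle-|\phi'-\phi''|^2\Bigr).$$

\begin{proposition}\label{hodge}
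One has $\psi\geq\sum_e\ell_eS_e(U)$.
\end{proposition}

\begin{proof}
We use divisors with coefficients in $U$. The divisor $Z:=2\sum\cR_\tau\otimes u_\tau$ satisfies $Z^2=-\psi$. It has degree zero on the fibres, because $\sum u_\tau=0$. The nodes above $e$ cut the fibre of $\cY$ into connected curves $Y'_x$ for $x\in G/G'$, and $Y''_x$ for $x\in G/G''$. For vectors $\phi',\phi''$ realizing the maximum, set
$$V_e:=\ell_e\Bigl(\sum_x Y'_x\otimes x\phi'+\sum_x Y''_x\otimes x\phi''\Bigr).$$
Then $Z\cdot V_e=\sum_{i\leq j}\langle u_{\tau_i},\phi'\rangle+\sum_{i>j}\langle u_{\tau_i},\phi''\rangle$. If $c$ has order $m$, there are $|G|/m$ nodes above $e$, each of thickness $\ell_e/m$. The coefficients of $V_e$ jump only across these nodes. Hence $V_e^2=-\ell_e|\phi'-\phi''|^2$, and $V_e\cdot V_{e'}=0$ for $e\neq e'$. The assertion is the inequality $(Z+\sum V_e)^2\leq0$ given by the Hodge index theorem.
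\end{proof}

\subsection{The representation of shape $(k-2,2)$}
Here the $u_\tau$ are the normalized projections of the basis vectors of the permutation representation on transpositions. They satisfy $\sum_{y\neq x}u_{(xy)}=0$ for each letter $x$. It follows that $\langle u_\tau,u_{\tau'}\rangle$ equals $-\frac1{k-2}$ if $\tau,\tau'$ share exactly one letter, and $\frac2{(k-2)(k-3)}$ if they are disjoint. For this representation we write simply $S_e$.

Take $\phi''=0$ and $\phi'=\sum j_v\bar u_v$. The sum is over the left vertices with $k_v\geq2$, and $\bar u_v$ is the average of $u_\tau$ over the transpositions supported on $v$. Then $\phi'$ is the projection of $\sum_{i\leq j}u_{\tau_i}$ to $U^{G'}$, and the cross terms in $|\phi'|^2$ are positive. Thus
\begin{equation}\label{block}
S_e\geq|\phi'|^2\geq\sum_{v\ \mathrm{left},\ k_v\geq2}\frac{2j_v^2}{k_v(k_v-1)}\cdot\frac{(k-k_v)(k-k_v-1)}{(k-2)(k-3)} .
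\end{equation}
The same holds with left and right exchanged. For the types $\Delta,T,D$, the value of $|\phi'|^2$ is respectively
\begin{equation}\label{cherry}
4,\qquad \frac43-\frac8{3(k-2)},\qquad 2+\frac4{(k-2)(k-3)} .
\end{equation}
In case (s1) we get $S_e\geq9$. In case (s2), let $x,y,z$ be the three letters, with $c=(xy)$. The choice $\phi'=u_{(xy)}+u_{(xz)}+u_{(yz)}$ and $\phi''=u_{(xy)}$ gives $S_e\geq6-o(1)$. Indeed, one of the transpositions on the right equals $(xy)$, and the others are equal to it or disjoint from it.

\begin{proposition}\label{A}
One has
$$\kk\geq\frac{\Psi}{20}+\Bigl(\frac2{k^2}-\frac1{b-1}\Bigr)\ell_D-\frac2k(\ell_\Delta+\ell_T).$$
\end{proposition}

\begin{proof}
By Proposition \ref{hodge}, $\kk\geq\sum\ell_e\bigl(\frac12\psi_e+\frac12S_e-1-n_e\bigr)$. For $j=2$, use (\ref{cherry}) and $\psi_e=2-\frac2{b-1}$. For $j\geq3$ we claim that the bracket is at least $\psi_e/20$. If $j\geq5$, this follows from $\psi_e\geq5-o(1)$. If $j=3$ or $j=4$, then $\psi_e=j-o(1)$, and (\ref{block}) together with $k_v\leq j_v+1$ gives $S_e\geq\frac32-o(1)$. This suffices when $n_e=1$. For special nodes use $S_e\geq6-o(1)$.
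\end{proof}

\subsection{The standard representation}
We set $r:=b/k$.

\begin{proposition}\label{flow}
There are real numbers $J_i$ attached to the edges of the graphs $\Gamma_e$, such that
\begin{equation}\label{div}
\sum_{i\ni v}J_i=j_v\ \text{ for $v$ left},\qquad \sum_{i\ni v}(\mu_ir-J_i)=j_v\ \text{ for $v$ right},
\end{equation}
and such that the numbers $Q_e:=\sum_iJ_i(J_i-\mu_ir)/\mu_i$ satisfy
$$\Bigl(r-\frac12\Bigr)\psi+\sum_e\ell_eQ_e\leq0 .$$
\end{proposition}

\begin{proof}
Let $U\subset\mathbb R^k$ be the hyperplane of vectors with sum zero, and set
$$u_{(xy)}:=s^{-1}\Bigl(\mathbf e_x+\mathbf e_y-\frac2k\mathbf 1\Bigr),\qquad\text{where } s^2=2-\frac4k .$$
Put $q_v:=j_v-k_vj/k$ on the left and $q_v:=j_v-k_v(b-j)/k$ on the right. Since $\Gamma_e$ is connected and $\sum q_v=0$, there is a function $\varphi$ on its vertices with the following property. The currents $I_i:=\mu_i(\varphi(v')-\varphi(v''))$, flowing from the left end $v'$ to the right end $v''$ of each edge, have net outflow $q_v$ at every vertex $v$. Then $\sum q_v\varphi(v)=\sum I_i^2/\mu_i$.

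The values of $\varphi$ on the left and on the right define two vectors of $\mathbb R^k$. We take for $\phi',\phi''$ their projections to $U$, multiplied by $2/s$, and obtain
$$S_e(U)\geq\frac{2k}{k-2}\sum_i\frac{I_i^2}{\mu_i}.$$
The numbers $J_i:=I_i+\mu_ij/k$ satisfy (\ref{div}). As $\sum I_i=0$, we have $\sum I_i^2/\mu_i=Q_e+\frac{b-1}k\psi_e$. Now apply Proposition \ref{hodge}.
\end{proof}

Exchanging left and right replaces $J_i$ by $\mu_ir-J_i$ and does not change $Q_e$.

\section{The Brill-Noether divisor along the gonality strata}

We bound the multiplicity of the Brill-Noether divisor along $\cM^1_{g,k}$ by means of a single family of elliptic chains. We then use the standard device of replacing a section by its first non-vanishing jet.

\begin{proposition}\label{slope}
Every test family satisfies
$$\sum_e\ell_e\epsilon_e\leq\Bigl(6+O\Bigl(\frac1g+\frac g{k^3}\Bigr)\Bigr)\lambda .$$
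\end{proposition}

\begin{proof}
Fix a very general elliptic curve $(E,0)$. For $t\in E\setminus\{0\}$, let $C_t$ be the chain of $g$ copies of $E$ in which the point $t$ of each copy is glued to the point $0$ of the next one.

We first find an effective $\mathbb Q$-divisor $\mathfrak D$ on $\mm_g$ which does not contain $[C_t]$ for general $t$, and has class
\begin{equation}\label{D}
\mathfrak D\equiv\bigl(6+O(1/g)\bigr)\lambda-\delta_0-\sum_{i\geq1}b_i\delta_i,\qquad 3\leq b_i\leq2g .
\end{equation}
For odd $g$, a positive multiple of the divisor $\mm^1_{g,(g+1)/2}$ has class
$$\Bigl(6+\frac{12}{g+1}\Bigr)\lambda-\delta_0-\sum_{i\geq1}\frac{6i(g-i)}{g+1}\delta_i,$$
see \cite{HM}. By \cite{EH1}, it contains no curve of compact type whose components are very general pointed curves. So it has the required properties.

For even $g$, we pull this divisor back from $\mm_{g+1}$ to $\mm_{g,1}$ by attaching the tail $(E,0)$. For the same reason, the pull-back $\mathfrak D'$ meets the fibre of $p:\mm_{g,1}\to\mm_g$ over a very general $[C_t]$ in finitely many points. Since $\omega_p$ is nef, there are ample effective $\mathbb Q$-divisors $H$, with class arbitrarily close to $\omega_p$, which miss these points and meet $\mathfrak D'$ properly. Write $b_i':=6i(g+1-i)/(g+2)$. Then
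$$\frac{p_*(\mathfrak D'\cdot\omega_p)}{2g-2}=\Bigl(6+\frac{12}{g+2}\Bigr)\lambda-\delta_0+\frac{b_1'}{2g-2}(12\lambda-\delta)-\sum_{i\geq1}\bar b_i\delta_i,$$
where $\delta$ is the total boundary and $\bar b_i$ is a weighted average of $b'_i$ and $b'_{i+1}$. Hence a multiple of $p_*(\mathfrak D'\cdot H)$ satisfies (\ref{D}).

The curves $C_t$ extend to a family of stable curves over $E$. Each middle component sweeps out the blow-up of $E\times E$ at the origin, and the two end components are constant. On this family $\lambda=\delta_0=0$. Each of the $g-1$ persistent nodes contributes at least $-2$ to the boundary, and the nodes appearing at $t=0$ contribute positively. So $\mathfrak D$ has degree at most $4g^2$ on this family.

Let $M$ be the multiplicity of $\mathfrak D$, on the moduli stack, at a general point of $\cM^1_{g,k}$. If $t$ has order $m$ with $2\leq m\leq k$, then $C_t$ is stably equivalent to an admissible cover of degree $m$, totally ramified at the nodes. Thus $[C_t]\in\mm^1_{g,k}$, and $\mathfrak D$ has multiplicity at least $M$ at $[C_t]$. The number of such points $t$ is at least $\sum_{m=2}^km^2/2\geq k^3/6$. We conclude that
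$$M\leq 24g^2/k^3 .$$

We may assume that the multiplicity equals $M$ on $X^0$. For sufficiently divisible $N$, the jet of order $NM$ of an equation of $N\mathfrak D$ restricts on $B$ to a non-zero section of $\mathrm{Sym}^{NM}(\Omega)\otimes\OO(N\mathfrak D)$, where $\Omega$ is the pull-back of the cotangent bundle of the moduli stack. Let $\omega$ be the dualizing sheaf of the stable model of $\cC\to B$, and let $W$ be the direct image of $\omega^{\otimes2}$. As $\Omega\subset W$, we obtain $\mathfrak D\cdot B\geq-M\mu_{\max}(W)$.

If a line bundle $A$ maps non-trivially to $W$, then $2\omega-A$ is effective. Intersecting with the nef class $\omega$ gives $(g-1)\deg A\leq\omega^2\leq12\lambda$. The same holds after every finite base change, so $\mu_{\max}(W)\leq12\lambda/(g-1)$. Therefore $\mathfrak D\cdot B\geq-O(g/k^3)\lambda$, and we conclude by (\ref{classes}) and (\ref{D}).
\end{proof}

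We now combine this with Section 3. Set $R:=r-2=(2g-2)/k$ and
$$\zeta:=\frac9{8R^2},\quad\theta:=R\zeta,\quad\eta:=\frac14-\frac\theta2,\quad\beta:=1+2\theta+\zeta,\quad\beta':=\beta+\zeta .$$
Since $g\geq2k-2$ and $k$ is large, we have $R\geq3.9$. Hence $\theta\leq0.29$ and $2\eta\geq0.21$. For a node $e$ and an edge $i$ of $\Gamma_e$, we define
$$\Phi_i:=\frac{\beta'}2\Bigl(\mu_i-\frac1{\mu_i}\Bigr)+\frac{\beta w_i}{\mu_i}+\frac{\zeta J_i(J_i-\mu_ir)}{\mu_i},\qquad\Phi(e):=\eta S_e+\sum_i\Phi_i .$$

\begin{lemma}\label{edges}
The number $\Phi(e)-1-n_e$ is at least $-\frac1k$ for type $T$, at least $\frac2{5k^2}$ for type $D$, and at least $0$ for type $\Delta$ when $\Gamma_e$ has an essential edge. For all other nodes it is at least $\frac1{10}$.
\end{lemma}

\begin{proof}
We write $J_i=\mu_i(1+Rz_i)$, so that exchanging the sides replaces $z_i$ by $1-z_i$. Dropping the index on the right-hand side, we have
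$$\Phi_i=\frac\mu2-\frac98\mu z(1-z)+\frac1\mu\Bigl(w\beta-\frac{\beta'}2\Bigr).$$
The last bracket equals $\frac12+\theta$ if the edge is not a bridge. It is at least $5(\frac12+\theta)$ for an essential bridge. In particular, every essential edge satisfies
\begin{equation}\label{ess}
\Phi_i\geq\frac7{32}\mu+\frac1{2\mu}\geq\frac12 .
\end{equation}

Now take an inessential edge. By symmetry, suppose that its left end lies in the part of genus $0$. That part is a tree of rational vertices, of total degree $h$ on the right, say, and $h+\mu$ on the left. By (\ref{rh}) it carries $2h+\mu-1$ branch points, so (\ref{div}) gives $J=\mu-1-hR$. Therefore
$$\Phi_i=\frac12\Bigl(\mu-\frac1\mu\Bigr)+\frac\zeta\mu\Bigl((1+hR)(1+hR+\mu R)-R-1\Bigr).$$
If $h=0$, the edge ends in a rational leaf. If $h\geq1$, we call it \emph{long}. In these two cases we find respectively
\begin{equation}\label{iness}
\Phi_i=\frac12\Bigl(\mu-\frac1\mu\Bigr)+\theta\Bigl(1-\frac1\mu\Bigr)\qquad\text{and}\qquad\Phi_i\geq\frac94+\theta\Bigl(1+\frac1\mu\Bigr).
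\end{equation}
In particular all $\Phi_i$ are non-negative. Note also that at a rational vertex of valence $2$, either both edges are essential, or both are inessential and one of them is long.

\smallskip
\noindent\emph{Nodes with $j=2$.} For the types $T$ and $D$ all left vertices are rational leaves. By (\ref{cherry}) and (\ref{iness}), $\Phi(e)$ is at least $\frac53-\frac{8\eta}{3(k-2)}$ and $2+\frac{4\eta}{(k-2)(k-3)}$ respectively. For type $\Delta$ we have $\eta S_e\geq1-2\theta$. The left vertex of degree $2$ has two edges with $\mu=1$, and $z_1+z_2=0$. If they are essential, then $\Phi_1+\Phi_2\geq2+2\theta$, so $\Phi(e)\geq3$. Otherwise one of them is long, and $\Phi(e)\geq\frac{13}4$.

\smallskip
\noindent\emph{Special nodes.} In case (s1) there is an essential bridge with $\mu=2$, so
$$\Phi(e)\geq9\eta+\frac7{16}+\frac52\Bigl(\frac12+\theta\Bigr)>3.3 .$$
In case (s2), the left vertex of degree $3$ is rational, and its two edges are bridges with $\mu=1$ and $\mu=2$. If they are essential, then $\Phi(e)\geq\frac{15}4$. Otherwise $\Phi(e)\geq\frac94+\theta+(6-o(1))\eta>3.1$.

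\smallskip
\noindent\emph{All other nodes.} Suppose that $\Phi(e)<2.1$. Then there is no long edge. By (\ref{ess}) and (\ref{iness}), the sum of the $\mu_i$ over the edges not ending in a vertex of degree $1$ is at most $10$. So one of the two sides has at least $k/2-5$ vertices of degree $1$. We call that side the left. We thereby drop the convention $j\leq b/2$, and retain only $j\geq3$. Every left vertex then has degree at most $k/2+5$.

If all left vertices are rational leaves, their degrees are at most $10$, and $\sum(k_v-1)=j\geq3$. Then (\ref{block}) and (\ref{iness}) give the contradiction
$$\Phi(e)\geq\sum_{v\ \mathrm{left}}\Bigl(\frac{k_v+1}2-\frac1{k_v}\Bigr)-o(1)\geq\frac94-o(1).$$

So there is a left vertex $v$ which is not a rational leaf. By (\ref{rh}) we have $j_v\geq k_v$. Its inessential edges lead to rational leaves on the right, and have $z_i>1$. Since $k_v<k$ and $\Gamma_e$ is connected, $v$ has an essential edge.

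Assume first that $k_v>\sqrt k$. Every essential edge has $z_i\geq-1$, since $\Phi_i<2.1$, and an edge leading to a right vertex of degree $1$ has $J_i=r$. Hence $j_v\geq(k_v-20)r$ by (\ref{div}). Now (\ref{block}) gives $\eta S_e\geq(\frac14-o(1))\cdot2\eta r^2>1.8$. Together with (\ref{ess}), this is a contradiction.

Assume finally that $k_v\leq\sqrt k$. Let $m$ be the sum of the $\mu_i$ over the essential edges at $v$. Let $\bar z$ be the average of their $z_i$ with weights $\mu_i$, and let $z$ be the point of $[0,1]$ nearest to $\bar z$. By (\ref{div}) and the inequality $j_v\geq k_v$, we have $j_v/k_v\geq1+Rz$. So (\ref{block}) gives
$$\eta S_e\geq(0.21-o(1))(1+3.9z)^2 .$$
If $v$ has only one essential edge, that edge is a bridge. If it has several, they satisfy $\sum1/\mu_i\geq4/m$. In both cases, by convexity,
$$\sum_i\Phi_i\geq\frac m2\Bigl(1-\frac94z(1-z)\Bigr)+\frac2m\geq2\sqrt{1-\frac94z(1-z)}\geq2-\frac94z .$$
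Since $0.21(1+3.9z)^2-\frac94z\geq0.18$ for all $z$, we get $\Phi(e)\geq2.18-o(1)$. This is again a contradiction.
\end{proof}

\begin{proposition}\label{B}
If $b\leq k^2$, then
$$\Bigl(1+\frac9k\Bigr)\kk\geq\Bigl(\frac6{R^2}-O\Bigl(\frac1k\Bigr)\Bigr)\lambda+\frac2{5k^2}\,\ell_D .$$
\end{proposition}

\begin{proof}
Under our assumption, Proposition \ref{slope} reads $\sum\ell_e\epsilon_e\leq(6+O(1/k))\lambda$. The constants satisfy $\frac34\beta'+\eta-\zeta(r-\frac12)=1$, so by (\ref{classes}),
$$\psi=\beta'\Bigl(6\lambda+\frac12\sum_e\ell_e\nu_e\Bigr)+\eta\psi-\zeta\Bigl(r-\frac12\Bigr)\psi .$$
We apply Propositions \ref{hodge} and \ref{flow} to the last two terms, and use Proposition \ref{slope} with weight $\beta$. This gives
$$\kk\geq\bigl(6\zeta-O(1/k)\bigr)\lambda+\sum_e\ell_e\bigl(\Phi(e)-1-n_e\bigr).$$
It remains to remove the negative coefficient for type $T$. By (\ref{classes}) and Proposition \ref{slope}, we also have
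$$\kk=8\lambda+\sum_e\ell_e\Bigl(\frac23\nu_e-1-n_e\Bigr)\geq-O(1)\lambda+\sum_e\ell_e\Bigl(\frac23\nu_e+\frac32\epsilon_e-1-n_e\Bigr).$$
The last bracket equals $\frac19$ for type $T$ and $0$ for type $D$. It is non-negative for type $\Delta$ with essential edges, and it is always at least $-3$. We add $9/k$ times this inequality to the previous one and apply Lemma \ref{edges}.
\end{proof}

\section{Resolvent bundles and Bogomolov's inequality}

Let $V$ be an irreducible unitary representation of $G$. For a transposition $\tau$ we write $V=V^+\oplus V^-$ for its eigenspaces, and we set $p_V:=\dim V^-/\dim V$. We denote by $\EE$ the average over $V$ with the Plancherel weights $(\dim V)^2/|G|$. By the orthogonality relations,
\begin{equation}\label{planch}
\EE(p_V)=\frac12,\qquad\EE\Bigl(\bigl(p_V-\tfrac12\bigr)^2\Bigr)=\frac1{2k(k-1)} .
\end{equation}
A smooth $G$-cover $f:Y\to\PP^1$ in $\cH_{g,k}$ defines the \emph{resolvent bundle} $E_V:=(f_*\OO_Y\otimes V)^G$, studied in \cite{CVZ}. Near a branch point with local coordinate $z$, it is $(\OO\otimes V^+)\oplus(z^{1/2}\OO\otimes V^-)$. Accordingly, its fibre at a branch point splits as $E^+\oplus E^-$. We let $E_V^\flat\subset E_V$ be the subsheaf obtained by replacing $z^{1/2}$ with $z^{3/2}$ at all branch points.

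Bogomolov expressions of Tschirnhausen and syzygy bundles are used to produce divisors on Hurwitz spaces in \cite{P} and \cite{DP}. The average over $V$ taken below is closely related to the index of $\cY$. For the positivity of the index of Galois closures, compare \cite{Mi}.

\subsection{The instability of a general resolvent bundle}
For a bundle $E=\bigoplus\OO(a_i)$ on $\PP^1$ of slope $\mu(E)$, we set $\var(E):=\sum(a_i-\mu(E))^2$. This number can only increase under specialization, and in particular on passing to the graded bundle of a filtration. We index the Harder-Narasimhan filtration by $F^n:=\bigoplus_{a_i\geq n}\OO(a_i)$, for $n\in\mathbb Z$. All the sums over $n$ below have finitely many non-zero terms. Summation by parts gives
$$\sum_n\bigl(\deg F^n-\mu(E)\rk F^n\bigr)=\var(E).$$
Suppose $E'$ is a bundle of the same rank, filtered by subbundles $F'^n$ with $\rk F'^n=\rk F^n$. Bounding $\deg F'^n$ by the sum of the largest degrees of summands of $E'$, and using the Cauchy-Schwarz inequality, we get
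\begin{equation}\label{cs}
\sum_n\bigl(\deg F'^n-\mu(E')\rk F'^n\bigr)\leq\sqrt{\var(E)\var(E')}\leq\var(E)+\frac14\var(E').
\end{equation}

\begin{lemma}\label{variance}
For a general cover, $\EE\bigl(\var(E^\flat_V)/\dim V\bigr)\leq8b$.
\end{lemma}

\begin{proof}
Fix distinct points $z_1,\ldots,z_{b/2}\in\mathbb C$. Given transpositions $\tau_1,\ldots,\tau_m$, let $E_m\subset\OO\otimes V$ be the sheaf of sections $s$ such that $(1-\tau_i)s$ vanishes to order $3$ at $z_i$ for all $i\leq m$. Suppose that $\tau_1,\ldots,\tau_{b/2}$ generate $G$, and consider the covers with monodromy $(\tau_1,\tau_1,\tau_2,\tau_2,\ldots)$ at the points $z_i\pm t$. As $t\to0$, the function $((z-z_i)^2-t^2)^{3/2}$ tends to $(z-z_i)^3$, so $E^\flat_V$ specializes to $E_{b/2}$. It therefore suffices to choose generators $\tau_i$, independent of $V$, such that $v_m:=\EE(\var(E_m)/\dim V)$ satisfies $v_m\leq16m$ for all $m$.

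Suppose $E_m=\bigoplus\OO(a_i)$ has been constructed, with Harder-Narasimhan filtration $F^n$, and let $\tau=\tau_{m+1}$. The fibre of $E_m$ at $z_{m+1}$ is $V$. Let $\Pi_n$ be the orthogonal projection onto the fibre of $F^n$, and let $A_V:=\sum_n(\Pi_n-\rk F^n/\dim V)$. This is a traceless Hermitian operator, and $\tr(A_V^2)=\var(E_m)$.

Since $E_m(-3z_{m+1})\subset E_{m+1}\subset E_m$, the graded bundle of the filtration $F^n\cap E_{m+1}$ has the form $\bigoplus\OO(a_i-c_i)$ with $0\leq c_i\leq3$. The mean of the $c_i$ is $3p_V$. Set $\Pi^-:=(1-\tau)/2$. The colength of $F^n\cap E_{m+1}$ in $F^n$ is at least $3\rk(\Pi^-\Pi_n)\geq3\tr(\Pi^-\Pi_n)$. Summation by parts gives
$$\sum_i\bigl(a_i-\mu(E_m)\bigr)(c_i-3p_V)\geq3\sum_n\tr\bigl((\Pi^--p_V)\Pi_n\bigr)=-\frac32\tr(A_V\tau).$$
It follows that $\var(E_{m+1})\leq\var(E_m)+3\tr(A_V\tau)+\frac94\dim V$.

The operators $A_V$ define an element $\sum_xA_x\,x$ of the group algebra. By the Plancherel formula, $\sum|A_x|^2=v_m$ and
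$$v_{m+1}\leq v_m+3A_\tau+\frac94 .$$
If $m<k-1$, we choose $\tau$ among the $m+1$ transpositions $(i,m+2)$ with $i\leq m+1$, in such a way that $A_\tau\leq\sqrt{v_m/(m+1)}\leq4$. The first $k-1$ transpositions then generate $G$. For $m\geq k-1$, note that $\sum_\tau A_\tau=0$, because the sum of all transpositions is central and each $A_V$ is traceless. So we can choose $\tau$ with $A_\tau\leq0$. In both cases $v_{m+1}\leq16(m+1)$.
\end{proof}

For a general cover, let $F^n$ be the Harder-Narasimhan filtration of $E_V$, and let $d_n$ be the dimension of $F^n\cap E^-$ at a branch point. This does not depend on the branch point. Indeed, the cube of each elementary braid fixes the tuple $((12),\ldots,(12),(23),(23),(34),(34),\ldots)$, so the monodromy over $\cH_{g,k}$ permutes the branch points transitively. We set
$$\Theta_V:=\frac1{\dim V}\sum_n\bigl(p_V\rk F^n-d_n\bigr).$$

\begin{lemma}\label{theta}
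One has $\EE(\Theta_V)\leq\frac52$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the projection of the fibre at a branch point $z_1$ onto $E^-$ along $E^+$. We first show that
\begin{equation}\label{trans}
\Pi(F^n)\subset F^{n-1}.
\end{equation}
This is a form of the transversality familiar for general isomonodromic deformations, compare \cite{BHH} and \cite{LL}. Assume that $\infty$ is not a branch point, and let $z_1$ move while the other branch points stay fixed. The splitting type is locally constant, so a section $s$ of $E_V(-n\infty)$ extends to the family. Near $z_1$ we have $s=s^++(z-z_1)^{1/2}s^-$. Thus $\partial s/\partial z_1$ is a section of $E_V(z_1-n\infty)$ with residue $-\frac12\Pi s(z_1)$. If $s'$ is a section of $E_V^\vee((n-2)\infty)$, the form $\langle\partial s/\partial z_1,s'\rangle\,dz$ has at most one simple pole on $\PP^1$, so it is zero. Hence $\langle\Pi s(z_1),s'(z_1)\rangle=0$. The sections $s$ generate $F^n$, and the sections $s'$ generate the annihilator of $F^{n-1}$. This proves (\ref{trans}).

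The sheaf $E^\flat_V$ is the kernel of the map from $E_V$ to the sum of the spaces $E^-$. So $\mu(E^\flat_V)=\mu(E_V)-bp_V$, and (\ref{trans}) gives $\deg(F^n\cap E^\flat_V)\geq\deg F^n-bd_{n-1}$. Therefore
\begin{align*}
\sum_n\bigl(\deg(F^n\cap E^\flat_V)-\mu(E^\flat_V)\rk F^n\bigr)&\geq\var(E_V)+b\sum_n\bigl(p_V\rk F^n-d_{n-1}\bigr)\\
&=\var(E_V)+b\,(\Theta_V-p_V)\dim V.
\end{align*}
Comparing with (\ref{cs}), we find $\Theta_V\leq p_V+\var(E^\flat_V)/(4b\dim V)$. We conclude by Lemma \ref{variance}.
\end{proof}

\subsection{The inequality for a test family}
We shrink $X^0$ so that the splitting types and the numbers $d_n$ take their general values on it.

\begin{proposition}\label{C}
Every test family satisfies
$$\ell_\Delta\leq\frac5{27}\,\ell_T+O\Bigl(\Psi+\Bigl(\frac1b+\frac1{k^2}\Bigr)(\ell_\Delta+\ell_T+\ell_D)\Bigr).$$
\end{proposition}

\begin{proof}
For a sheaf $\cG$ of positive rank on a resolution of $\cY$, we set
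$$\disc(\cG):=\frac{c_1(\cG)^2}{2(\rk\cG)^2}-\frac{\mathrm{ch}_2(\cG)}{\rk\cG}.$$
The relative Bogomolov inequality \cite{Mo} states that $\disc(\cG)\geq0$ if $\cG$ is torsion free and its restriction to the generic fibre is semistable.

\smallskip
\noindent\emph{Step 1: an extension of $f^*E_V$.}
Let $\cE_V\subset\OO_{\cY}\otimes V$ be the bundle of sections $s$ such that $(1-\tau)s$ vanishes along $\cR_\tau$ for all $\tau$. On smooth fibres it equals $f^*E_V$. We have $c_1(\cE_V)=-p_V(\dim V)\cR$ and $\mathrm{ch}_2(\cE_V)=\frac12p_V(\dim V)\cR^2$. Hence
$$\disc(\cE_V)=\frac{p_V(1-p_V)}8\,\psi\leq\frac\psi{32}.$$

We modify $\cE_V$ along the cherries. Let $Z$ be a cherry with node $e$ and write $\ell=\ell_e$, so that $Z^2=-1/\ell$. After contracting $Z$, there are local coordinates $(z,t)$ in which its two sections are $z=\pm t^\ell$. Then $w:=z/t^\ell$ is a coordinate on $Z$. Near $Z$ the cover is induced by a cover of the $w$-line with monodromy $\tau_1,\tau_2$ at $w=\pm1$.

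Over the affine $w$-line, the corresponding resolvent bundle has a basis $s_i(w)$ such that the vectors $w^{-\alpha_i}s_i(w)$ tend to a basis of $V$ as $w\to\infty$, for suitable exponents $\alpha_i$. It is enough to check this for the irreducible representations of $\langle\tau_1,\tau_2\rangle$. For characters one takes $1$, $(w\pm1)^{1/2}$ or $(w^2-1)^{1/2}$. For the two-dimensional representation of $\mathfrak S_3$, one takes $(y,y^{-1})$ and $(y^{-2},y^2)$, where $y^3=w+\sqrt{w^2-1}$. The mean of the $\alpha_i$ is $p_V$. For the regular representation of $\langle\tau_1,\tau_2\rangle$ we obtain:
$$
\begin{array}{c|ccc}
\text{type}&\Delta&T&D\\ \hline
\text{exponents}&0,1&0,\frac13,\frac13,\frac23,\frac23,1&0,\frac12,\frac12,1\\
\text{their variance}&1/4&11/108&1/8
\end{array}
$$

Near $f^{-1}(Z)$, the sections $t^{\ell\alpha_i}s_i(w)$ identify $\cE_V$ with $\bigoplus\OO(\alpha_i\ell f^*Z)$. Indeed, the divisor $\alpha_i\ell f^*Z$ has equation $z^{\alpha_i}$ near the nodes and $t^{\ell\alpha_i}$ elsewhere on $f^{-1}(Z)$. Let $\cE'_V\subset\cE_V$ be the bundle generated by these sections near each cherry, and equal to $\cE_V$ elsewhere. It is trivial near $f^{-1}(Z)$, and $(\ell f^*Z)^2=-\ell$. So each cherry lowers $\disc$ by $\ell/2$ times the variance of the $\alpha_i$. The Plancherel average of these variances is the variance in the table minus the variance of $p_V$. By (\ref{planch}),
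\begin{equation}\label{upper}
\EE\bigl(\disc\cE'_V\bigr)\leq\frac\psi{32}-\frac{\ell_\Delta}8-\frac{11\,\ell_T}{216}-\frac{\ell_D}{16}+\frac{\ell_\Delta+\ell_T+\ell_D}{k^2}.
\end{equation}

\smallskip
\noindent\emph{Step 2: a nef class.}
In each singular fibre of $\cP$, choose a component such that every branch issuing from it carries at most $b/2$ marked points, and contract all the other components. We obtain a $\PP^1$-bundle over $B$, on which all cherries are contracted. Let $\mathfrak f$ be the class of a fibre, and let $h$ be the class with $h^2=0$ and $h\cdot\mathfrak f=1$. The image of $\sigma_i$ has class $h+x_i\mathfrak f$. Summing the intersection numbers of pairs of distinct sections, we find
\begin{equation}\label{xi}
0\leq\xi:=\sum_ix_i=\frac1{b-1}\sum_e\binom{j_e}2\ell_e\leq\frac{\ell_\Delta+\ell_T+\ell_D}{b-1}+\frac\Psi2 .
\end{equation}
The class $H:=h+\frac\xi{b-2}\mathfrak f$ is nef. To see this, let $x_1$ be the smallest of the $x_i$. If $x_1\geq0$, then $h+x_1\mathfrak f$ is nef and $x_1\leq\xi/b$. If $x_1<0$, then the first section is negative and $h-x_1\mathfrak f$ is nef. In that case $x_i\geq-x_1$ for $i>1$, so $-x_1\leq\xi/(b-2)$. We pull these classes back to a resolution of $\cY$. There,
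$$0\leq\cR\cdot H\leq\frac32\xi,\qquad c_1(\cE'_V)\cdot H=-p_V(\dim V)\,\cR\cdot H .$$

\smallskip
\noindent\emph{Step 3: a lower bound for the discriminant.}
On the resolution, extend the filtration $f^*F^n$ from the generic fibre to saturated subsheaves $\cF^n\subset\cE'_V$. For each non-zero quotient $\cG_n:=\cF^n/\cF^{n+1}$, of rank $r_n$, set
$$\gamma_n:=\frac{c_1(\cG_n)}{r_n}-\frac{c_1(\cE'_V)}{\dim V},\qquad\text{so that}\quad\gamma_n\cdot\mathfrak f=n-\mu(E_V).$$
Bogomolov's inequality applies to $\cG_n$, and the Hodge index theorem gives $\gamma_n^2\leq2(\gamma_n\cdot\mathfrak f)(\gamma_n\cdot h)$. Thus
$$(\dim V)\disc(\cE'_V)=\sum_nr_n\Bigl(\disc(\cG_n)-\frac12\gamma_n^2\Bigr)\geq-\Lambda\cdot h,$$
where
$$\Lambda:=\sum_nr_n\bigl(n-\mu(E_V)\bigr)\gamma_n=\sum_n\Bigl(c_1(\cF^n)-\frac{\rk F^n}{\dim V}\,c_1(\cE'_V)\Bigr).$$
As $\Lambda\cdot\mathfrak f=\var(E_V)\geq0$, we have $\Lambda\cdot h\leq\Lambda\cdot H$.

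At a general point of any component of $\cR$, the kernel of $\cE'_V\to\OO\otimes V$ on the fibre is $E^-$. So the inclusion $\cF^n\to\OO\otimes V$ drops rank by $d_n$ along $\cR$, and the class $-c_1(\cF^n)-d_n\cR$ is effective. Since $H$ is nef, this gives $\Lambda\cdot H\leq(\dim V)\,\Theta_V\,\cR\cdot H$. By Lemma \ref{theta},
$$\EE\bigl(\disc\cE'_V\bigr)\geq-\frac52\,\cR\cdot H\geq-4\xi .$$
We combine this with (\ref{upper}), (\ref{xi}) and the inequality $\psi\leq2(\ell_\Delta+\ell_T+\ell_D)+\Psi$, and multiply by $16$.
\end{proof}

\section{The Kodaira dimension of $\cH_{g,k}$}

\noindent\emph{Proof of Theorem \ref{psef}.}
By Proposition \ref{can} and \cite{BDPP}, it suffices to show that $\kk\geq\lambda/k$ for every test family. Suppose that $\kk<\lambda/k$, and set $N:=\ell_\Delta+\ell_T+\Psi$. In formula (\ref{classes}) for $\lambda$, the nodes of type $D$ have a negative coefficient. Hence $0\leq\lambda\leq N$. We claim that
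\begin{equation}\label{small}
\Psi+\Bigl(\frac1b+\frac1{k^2}\Bigr)\ell_D=O\Bigl(\frac N{\sqrt k}\Bigr).
\end{equation}

If $b>k^2$, Proposition \ref{A} gives $\Psi/20+\ell_D/k^2\leq3N/k$, which proves the claim. If $b\leq k^2$, Proposition \ref{B} shows that $\lambda>0$ and that
$$\frac{6\lambda}{R^2}+\frac{2\ell_D}{5k^2}=O\Bigl(\frac\lambda k\Bigr).$$
Thus $1/R=O(1/\sqrt k)$ and $\ell_D=O(kN)$. Since $b>kR$, we get $\ell_D/b=O(N/\sqrt k)$. Proposition \ref{A} then gives the same bound for $\Psi$, and the claim is proved.

By the definition of $\kk$ and (\ref{small}), we have $\kk=-\ell_\Delta+\frac13\ell_T+O(N/\sqrt k)$. Our assumption and Proposition \ref{C} now yield
$$\frac13\,\ell_T\leq\ell_\Delta+O\Bigl(\frac N{\sqrt k}\Bigr)\leq\frac5{27}\,\ell_T+O\Bigl(\frac N{\sqrt k}\Bigr).$$
As $\frac5{27}<\frac13$, both $\ell_T$ and $\ell_\Delta$ are $O(N/\sqrt k)$. So $N=O(N/\sqrt k)$, which for large $k$ forces $N=0$. Then $\ell_D=0$ by (\ref{small}), and therefore $\kk=\lambda=0$. This contradicts $\kk<\lambda/k$.
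\hfill$\Box$

\medskip
\noindent\emph{Proof of Theorem \ref{main}.}
For $g\geq2k-2$, Theorem \ref{psef} expresses $K_X$ as the sum of a pseudo-effective class and the big class $\lambda/k$. So $\cH_{g,k}$ is of general type. This includes the assertion about the gonality strata.

Suppose $k\leq g\leq2k-3$. Then $\cH_{g,k}$ dominates $\cM_g$, and the fibre over a very general curve $C$ is birational to $W^1_k(C)$. This is an irreducible proper subvariety of positive dimension of a simple abelian variety, see \cite{ACGH}, so it is of general type by Ueno's theorem \cite{U}. We may assume $k_0\geq24$, so that $\cM_g$ is of general type by \cite{HM} and \cite{EH2}. The Kodaira dimension is additive in fibrations over a base of general type \cite{V}. Hence $\cH_{g,k}$ is of general type.

The cases $g<k$ were recalled after the statement of the theorem.
\hfill$\Box$

\end{document}
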